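\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\tg}{\tilde g}
\newcommand{\tM}{\widetilde M}
\newcommand{\tN}{\widetilde N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}

\title[Lens rigidity without a convex foliation]{Lens rigidity without a convex foliation: magnetic systems with a potential and metrics with a symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
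We consider a charged particle in a magnetic field and a potential on a compact Riemannian manifold of dimension $\geq 2$ with boundary. We show that the lens data at the energies in the range of the potential determine the manifold, the metric, the field and the potential, provided that particles released from rest leave the manifold without stopping again. We assume no convexity, simplicity or analyticity, and the conformal class is unknown. The same method proves Michel's boundary rigidity conjecture, in every dimension $\geq3$, for pairs of metrics invariant under a circle action. If the orbits are orthogonal to hypersurfaces, non-trapping can replace simplicity. An example shows that the condition on stopping cannot be dropped.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $g$ be a Riemannian metric, $\Omega$ a closed 2-form and $U$ a function on a manifold; all objects are smooth. The Lorentz force $Y$ is defined by $\langle Yv,w\rangle_g=\Omega(v,w)$. We call $(g,\Omega,U)$ a \emph{system}. Its \emph{trajectories} are the solutions of
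\begin{equation}\label{newton}
\nabla_{\dot\g}\dot\g=Y(\dot\g)-\nabla U .
\end{equation}
They define a flow $\phi_t$ on the tangent bundle which preserves the energy $\frac12|v|_g^2+U$. For $U=0$ they are the magnetic geodesics. The lens rigidity problem asks whether a system on a compact manifold is determined, up to a diffeomorphism fixing the boundary, by the entry and exit states of its trajectories and their travel times.

For the geodesic flow, Michel \cite{Mi} conjectured that the answer is yes on \emph{simple} manifolds, those with strictly convex boundary, no conjugate points and no trapped geodesics. One expects more generally that non-trapping and strict convexity of the boundary suffice. On surfaces this is known by work of Pestov and Uhlmann \cite{PU} and Alexakis and Lassas \cite{AL}. In higher dimensions both questions are open. The main positive results for smooth metrics require a foliation by strictly convex hypersurfaces. Under that condition, Stefanov, Uhlmann and Vasy recovered a conformal factor \cite{SUV16} and then the whole metric \cite{SUV21}, and Zhou \cite{Zh} recovered a conformal factor together with a magnetic field. The condition is a real restriction: Lam \cite{La} and Amar \cite{Am} have constructed simple manifolds without a convex foliation.

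Simple magnetic systems were studied in \cite{DPSU}, and simple systems with a potential in \cite{AZ,MT}. For a Euclidean metric, the potential and the field are determined by data at high energies \cite{GN,No,Jo}. The fixed energy result of \cite{Ni} again rests on a convex foliation. If the metric is unknown, the high energy limit leads back to the open problems above.

We use low energies instead. In dimension one this goes back to Abel \cite{Ab}, who recovered a monotone potential from the times of descent of a particle released from rest. We prove a version of his theorem in all dimensions, with an unknown metric and magnetic field.

Let $M$ and $\tM$ be compact connected $n$-manifolds with the same nonempty boundary. Attach the same open collar $O$ to both, obtaining $N=M\cup O$ and $\tN=\tM\cup O$. Consider systems $(g,\Omega,U)$ on $N$ and $(\tg,\tilde\Omega,\tilde U)$ on $\tN$ which coincide on $O$, the region where measurements are made. Given an open set $J\subset\R$, we say that they have \emph{the same lens data at the energies in $J$} if the following holds. Whenever a trajectory of either system with energy in $J$ lies in $O$ at two times $t_0<t_1$, some trajectory of the other system has the same position and velocity at $t_0$ and at $t_1$.

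For $x\in M$ let $\g_x$ be the trajectory of the first system with $\g_x(0)=x$ and $\dot\g_x(0)=0$. Our only dynamical hypothesis is:
\begin{itemize}
\item[(R)] There are $t_-<0<t_+$ such that $\g_x(t_\pm)\in O$, and $\dot\g_x(t)\neq0$ whenever $t\in[t_-,t_+]\setminus\{0\}$ and $\g_x(t)\in M$.
\end{itemize}
By a \emph{local isomorphism} we mean a local diffeomorphism which pulls back $(\tg,\tilde\Omega,\tilde U)$ to $(g,\Omega,U)$.

\begin{Theorem}\label{global}
Let $n\geq2$ and $c\in\R\cup\{\infty\}$. Assume that \textup{(R)} holds at every $x\in M$ with $U(x)<c$, and that the two systems have the same lens data at the energies in an open set $J\supset U(M)\cap(-\infty,c)$. Then the identity of $O$ extends to an injective local isomorphism $\psi:O\cup\{U<c\}\to\tN$. If $c=\infty$, then $\psi$ is a diffeomorphism of $N$ onto $\tN$.
\end{Theorem}

Nothing is assumed about the second system inside $\tM$, not even the topology of $\tM$. The first system may have conjugate points and trapped trajectories, and neither $\p M$ nor the level sets of $U$ need be convex (Example \ref{gravity}).

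\begin{Remark}
If $\Omega=0$, then (R) says only that $\g_x$ leaves $M$. Indeed, the flow is then reversible, so a trajectory which stops a second time retraces its path forever. With a magnetic field the second part of (R) is necessary: Example \ref{cycloid} gives non-isomorphic systems, with no trapped trajectories at all, whose lens data agree on an open set containing $U(M)$.
\end{Remark}

The method also applies to the classical problem for the geodesic flow. There, as usual, the lens data are the scattering relation and the lengths of geodesics, and unit vectors at the boundary are identified by their tangential parts.

\begin{Theorem}\label{killing}
Let $(M,g)$ and $(\tM,\tg)$ be compact connected manifolds of dimension $\geq3$ with strictly convex boundary, with the same boundary, boundary metric and lens data. Let $K\not\equiv0$ and $\tilde K$ be Killing fields of $g$ and $\tg$ which are tangent to the boundary and agree there. Assume that $(M,g)$ is non-trapping, and that no geodesic in $M$ is tangent to a nonzero value of $K$ at two different times. Then there is an isometry $M\to\tM$ fixing the boundary.
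\end{Theorem}

The condition on tangencies is automatic in two natural cases.

\begin{Corollary}\label{michel}
\textup{(a)} Two simple metrics on a manifold of dimension $\geq3$ which are invariant under a nontrivial circle action, and have the same boundary distance function, are isometric by a diffeomorphism fixing the boundary.

\textup{(b)} The condition on tangencies in Theorem \ref{killing} holds whenever $K$ is orthogonal to hypersurfaces, that is, $K^\flat\wedge dK^\flat=0$.
\end{Corollary}

Part (b) covers all non-trapping metrics with strictly convex boundary on a ball in $\R^2\times\R^{n-2}$ which are invariant under $O(2)$. It extends the theorem of Herglotz \cite{He} from full spherical symmetry to symmetry about one axis. Such manifolds need not admit a strictly convex function (Example \ref{warped}).

\begin{Remark}
We do not settle the two conjectures in general. Theorem \ref{global} needs a range of energies and a potential without critical points in the region to be recovered. In Theorem \ref{killing} both metrics must have the symmetry.
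\end{Remark}

Both theorems follow from a local result at a point of rest.

\begin{Theorem}\label{local}
Let two systems be defined near $p\in\R^n$, $n\geq2$. Assume that $dU(p)\neq0$ and that the systems coincide on $\{U<U(p)\}$. Assume also that for every sufficiently small $T>0$ we have $\phi_{2T}=\tilde\phi_{2T}$ in a neighborhood of $\phi_{-T}(p,0)$. Then there is a local isomorphism near $p$ which is the identity on $\{U<U(p)\}$.
\end{Theorem}

The closest earlier results are the local theorems at a strictly convex boundary point in \cite{SUV21,AL,Zh}. Without magnetic fields, one could approach Theorem \ref{local} by applying \cite{SUV21} or \cite{AL} to the Jacobi metrics at energies slightly above $U(p)$. We give a direct proof. Exponential weights and layer stripping come from Uhlmann and Vasy \cite{UV}, and our rescaling is in the spirit of Vasy's semiclassical approach \cite{Va}. The idea of an exact linear identity comes from Stefanov and Uhlmann \cite{SU98}.

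Two steps differ from those papers. First, we show that the difference of the Lagrangians itself, with no weight and no derivatives, integrates to zero over an auxiliary family of curves. Second, we fix the diffeomorphism by a wave equation, as in general relativity \cite{FB}. This gauge can be imposed by solving a Cauchy problem, at the cost of one derivative in the estimates. The first step makes that loss harmless. As a result we need only perturb a model with constant coefficients.

In Section 2 we reduce Theorem \ref{local} to a ray transform, and in Section 3 we prove that this transform is injective. Section 4 contains the proofs of the rigidity theorems, and Section 5 the examples.

\section{Reducing to a linear problem}

In this section we assume the hypotheses of Theorem \ref{local}. Choose coordinates $x=(x^1,x')$ centered at $p$ such that
$$U-U(p)=x^1-|x'|^2 .$$
The systems agree outside $\Pi=\{x^1\geq|x'|^2\}$, and hence to infinite order on $\p\Pi$. Put
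$$F=-\nabla U(p),\qquad\text{so that}\quad F^1=-|dU(p)|_g^2<0 .$$
The trajectory $\g_0$ at rest at $p$ has $\ddot\g_0(0)=F$, and $\g_0(t)\notin\Pi$ for small $t\neq0$. It is therefore a trajectory of both systems.

If $\Omega=d\alpha$, then \eqref{newton} has the Lagrangian and Hamiltonian
$$L(x,v)=\tfrac12|v|_g^2-\alpha(v)-U,\qquad H(x,\xi)=\tfrac12|\xi+\alpha|_g^2+U .$$
Let $(\eta^{ik})=\operatorname{diag}(-1,1,\dots,1)$ and $\Gamma^l=\eta^{ik}\Gamma^l_{ik}$, where $\Gamma^l_{ik}$ are the Christoffel symbols of $g$.

\begin{Lemma}\label{gauge}
After pulling back the second system by a local diffeomorphism which is the identity outside $\Pi$, we can choose $\alpha$ and $\tilde\alpha$ so that
$$f(x,v):=\tilde L-L=\tfrac12f_{ij}(x)v^iv^j+f_i(x)v^i+f_0(x)$$
vanishes for $x\notin\Pi$ and satisfies
\begin{equation}\label{gaugeeq}
f_1=0,\qquad \eta^{ik}\big(\p_if_{jk}-\tfrac12\p_jf_{ik}\big)=\Gamma^lf_{jl}.
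\end{equation}
\end{Lemma}

\begin{proof}
Near $0$ the hypersurface $\p\Pi$ is spacelike for $\eta$. Solve the semilinear wave system
$$\eta^{ik}\big(\p_i\p_k\Phi^a+\tilde\Gamma^a_{bc}(\Phi)\,\p_i\Phi^b\p_k\Phi^c\big)=\Gamma^l\p_l\Phi^a$$
with the Cauchy data of the identity map on $\p\Pi$. A smooth solution exists near $0$ \cite[Chapter VI]{Ho97}. The identity solves the system to infinite order on the noncharacteristic hypersurface $\p\Pi$, so $\Phi-\mathrm{id}$ is flat there. We redefine $\Phi$ to be the identity outside $\Pi$. It is then a local diffeomorphism.

By the transformation law for Christoffel symbols, the equation says that $\hat g=\Phi^*\tg$ satisfies $\eta^{ik}\Gamma^l_{ik}(\hat g)=\Gamma^l$. Lowering the index gives
$$\eta^{ik}\big(\p_i\hat g_{jk}-\tfrac12\p_j\hat g_{ik}\big)=\Gamma^l\hat g_{jl}.$$
The same identity holds for $g$. Subtracting gives the second equation in \eqref{gaugeeq}.

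Now let $\omega=\Phi^*\tilde\Omega-\Omega$ and $\beta_j(x)=\int_0^{x^1}\omega_{1j}(s,x')\,ds$. The form $\omega$ is closed and vanishes outside $\Pi$. Hence $d\beta=\omega$, $\beta_1=0$, and $\beta$ vanishes outside $\Pi$. Take any primitive $\alpha$ of $\Omega$ and put $\tilde\alpha=\alpha+\beta$.
\end{proof}

Since $\Phi$ is the identity near $\g_0(\pm T)$, the hypotheses of Theorem \ref{local} persist. It remains to show that $f=0$ near $0$.

\begin{Proposition}\label{identity}
For small $T>0$ there is a family of curves $\g_{x,v}:[-T,T]\to\R^n$, depending smoothly on $(x,v)$ near $(0,0)$, such that $\g_{x,v}(0)=x$, $\dot\g_{x,v}(0)=v$, $\g_{0,0}=\g_0$, and
\begin{equation}\label{ray}
\int_{-T}^Tf\big(\g_{x,v}(t),\dot\g_{x,v}(t)\big)\,dt=0 .
\end{equation}
\end{Proposition}

\begin{proof}
Let $\sigma_0$ be the momentum of $\g_0$ at time $-T$. For $\sigma$ near $\sigma_0$ solve
$$\p_tS+H(x,\p_xS)=0,\qquad S(-T,x,\sigma)=\sigma\cdot x ,$$
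and define $\tilde S$ in the same way from $\tilde H$. For small $T$, the method of characteristics gives smooth solutions for $|t|\leq T$ and $x$ in a fixed ball about $0$. Moreover $\p_x\p_\sigma S$ and $\p_x\p_\sigma\tilde S$ are $I+O(T)$.

The characteristic which starts at $(y,\sigma)$ and reaches $x$ at time $T$ has final momentum $\p_xS(T,x,\sigma)$, and $y=\p_\sigma S(T,x,\sigma)$. The two Hamiltonian flows have the same time $2T$ map near $(\g_0(-T),\sigma_0)$, because $L=\tilde L$ near $\g_0(\pm T)$. Thus $(S-\tilde S)(T,\cdot,\cdot)$ has zero differential near $(\g_0(T),\sigma_0)$. It vanishes at that point, since $L=\tilde L$ along $\g_0$. Hence
\begin{equation}\label{ends}
S=\tilde S\quad\text{at }t=-T,\qquad\text{and at }t=T\text{ near }(\g_0(T),\sigma_0).
\end{equation}

Let $V=\p_\xi H(x,\p_xS)$ and $\tilde V=\p_\xi\tilde H(x,\p_x\tilde S)$. Completing the square, for every vector $w$ we have
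\begin{align*}
L(x,w)-(\p_t+w\cdot\p_x)S&=\tfrac12|w-V|_g^2,\\
\tilde L(x,w)-(\p_t+w\cdot\p_x)\tilde S&=\tfrac12|w-\tilde V|_{\tg}^2 .
\end{align*}
Let $A$ and $\tilde A$ be the positive square roots of the matrices $(g_{ij})$ and $(\tg_{ij})$, and set
$$Z(t,x,\sigma)=(A+\tilde A)^{-1}(AV+\tilde A\tilde V).$$
Then $A(Z-V)=-\tilde A(Z-\tilde V)$, so the two right-hand sides agree for $w=Z$. Therefore
$$f(x,Z)=(\p_t+Z\cdot\p_x)(\tilde S-S).$$

Along $\g_0$, with $\sigma=\sigma_0$, we have $V=\tilde V=Z=\dot\g_0$. At $t=0$, $x=0$ we have $\p_\sigma Z=g^{-1}(0)(I+O(T))$, which is invertible. So $Z(0,x,\sigma)=v$ has a smooth solution $\sigma(x,v)$ near $(0,0)$, with $\sigma(0,0)=\sigma_0$. Let $\g_{x,v}$ be the integral curve of $Z(t,\cdot,\sigma(x,v))$ passing through $x$ at $t=0$. Integrating the last identity along it and using \eqref{ends} gives \eqref{ray}.
\end{proof}

\section{Injectivity of the ray transform}

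We keep the notation of Section 2 and prove the following linear statement.

\begin{Proposition}\label{linear}
Let $f(x,v)$ be a polynomial of degree $\leq2$ in $v$ with smooth coefficients which vanish outside $\Pi$. If $f$ satisfies \eqref{gaugeeq} and \eqref{ray}, then $f=0$ for $x$ near $0$.
\end{Proposition}

We will rescale by $x=hy$, $v=\sqrt h\,q$, $t=\sqrt h\,s$. As $h\to0$ the curves $\g_{x,v}$ with $x$ small approach the parabolas $y+sq+\frac12s^2F$ of free fall. Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

\subsection{A class of operators}

For a smooth matrix function $B(y,s,z)$ on $\R^n\times\R\times\R^n$ put
$$|B|_m=\max_{|\mu|\leq m}\sup\,(1+|s|+|z|)^m|\p^\mu B|,\qquad T_Bu(y)=\iint B(y,s,z)\,u(y+sz)\,dz\,ds .$$

\begin{Lemma}\label{amplitude}
Suppose all $|B|_m$ are finite. Then $\|T_Bu\|_{H^1}\leq C|B|_m\|u\|_{L^2}$, with $m$ and $C$ independent of $B$. If $B$ does not depend on $y$, then $T_B$ is a Fourier multiplier whose symbol $b$ satisfies, uniformly for $|\omega|=1$,
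\begin{equation}\label{limit}
\lim_{\lambda\to\infty}\lambda\, b(\lambda\omega)=2\pi\int_{\omega^\perp}B(0,z)\,dz .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\check B(y,s,\cdot)$ be the transform $\int e^{i\langle\cdot,z\rangle}B(y,s,z)\,dz$. Then $T_B$ is the pseudodifferential operator with symbol $b(y,\xi)=\int\check B(y,s,s\xi)\,ds$. For large $k$,
$$|\p_y^\mu\p_\xi^\nu b|\leq C\int|s|^{|\nu|}\langle s\rangle^{-k}\langle s\xi\rangle^{-k}\,ds\leq C\langle\xi\rangle^{-1-|\nu|},$$
with constants controlled by the $|B|_m$. So $b\in S^{-1}$, and the bound follows from \cite[Theorem 18.1.13]{Ho85}. For \eqref{limit}, rescale $s$ to get
$$\lambda\, b(\lambda\omega)=\int\check B(s/\lambda,s\omega)\,ds\ \longrightarrow\ \int\check B(0,s\omega)\,ds ,$$
and apply Fourier inversion in the direction $\omega$.
\end{proof}

\subsection{The model}

Let $\cP_j$ be the space of complex polynomials of degree $\leq j$ in $q\in\R^n$, with a fixed inner product. We write a function $u:\R^n\to\cP_2$ as
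$$u(y,q)=\tfrac12u_{ij}(y)q^iq^j+u_i(y)q^i+u_0(y).$$
For $\chi\in C_c^\infty(\R^n)$ define
$$N^0_\chi u(y)=\iint\chi(q)\,e^{sq^1+s^2F^1/2}\,u\big(y+sq+\tfrac12s^2F,\ q+sF\big)\,ds\,dq .$$
The substitution $z=q+sF/2$ shows that $N_\chi^0=T_{B_0}$, where $B_0(s,z)$ is the functional
$$R\mapsto\chi(z-sF/2)\,e^{sz^1}R(z+sF/2)\qquad\text{on }\cP_2 .$$
All $|B_0|_m$ are finite because $F^1<0$. Let $n_\chi(\xi)$ be the symbol of $N^0_\chi$.

For $Q:\R^n\to\cP_1$ put
$$DQ=q\cdot\p_yQ+q^1Q+F\cdot\p_qQ .$$
The symbol of $D$ is $D(\xi)=\zeta\cdot q+F\cdot\p_q$, where $\zeta=(1,0,\dots,0)+i\xi$. For $u=DQ$ the integrand of $N_\chi^0u$ is a derivative in $s$. Hence $N^0_\chi D=0$.

\begin{Lemma}\label{model}
Each $D(\xi):\cP_1\to\cP_2$ is injective, and $|D(\xi)Q|\geq C^{-1}\langle\xi\rangle|Q|$. There are finitely many $\chi_j\in C^\infty_c(\R^n)$ such that
$$|R|\leq C\langle\xi\rangle\sum_j|n_{\chi_j}(\xi)R|\qquad\text{for all }\xi\in\R^n\text{ and }R\perp\Ran D(\xi).$$
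\end{Lemma}

\begin{proof}
Compactify $\R^n$ radially. Then $\langle\xi\rangle^{-1}D(\xi)$ extends continuously, and its value at the boundary point $\omega$ is multiplication by $i\omega\cdot q$. Looking at terms of top degree, we see that it is injective everywhere. This gives the first claim. It also shows that the pairs $(\xi,R)$, with $\xi$ in the compactification and $R$ a unit vector orthogonal to the range, form a compact set.

By \eqref{limit}, $\langle\xi\rangle n_\chi(\xi)$ extends continuously as well. So it suffices to show, at each point of the compactification, that a polynomial $R$ annihilated for every $\chi$ lies in the range.

At a boundary point $\omega$, \eqref{limit} gives $\int_{\omega^\perp}\chi R=0$ for all $\chi$. Thus $R$ vanishes on $\omega^\perp$ and is divisible by $\omega\cdot q$.

At a finite $\xi$, the hypothesis says that
$$\int R(q+sF)\,e^{\zeta\cdot(sq+s^2F/2)}\,ds=0\qquad\text{for all }q\in\R^n.$$
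Use linear coordinates in $q$ whose first basis vector is $F$. Since $\zeta\cdot F\neq0$, the operator $D(\xi)$ raises the degree in the first variable by exactly one. Division therefore gives $R=D(\xi)Q+R_0$, with $Q\in\cP_1$ and $F\cdot\p_qR_0=0$. The first term integrates to zero. The second gives $R_0(q)$ times a Gaussian integral, which is nonzero. Hence $R_0=0$.
\end{proof}

We fix these functions $\chi_j$ from now on.

\subsection{Perturbing the model}

Write $\g_{x,v}(t)=x+tv+\frac12t^2a(x,v,t)$. Then $a$ is smooth and $a(0,0,0)=F$. Choose $0<\tau\leq T$, and then $r_0>0$, so that for $|x|,|v|\leq r_0$
\begin{gather*}
a^1\leq F^1/2\quad\text{and}\quad|t|\,|\p_va|\leq1\qquad\text{if }|t|\leq\tau,\\
\g_{x,v}(t)\notin\Pi\qquad\text{if }\tau/2\leq|t|\leq T .
\end{gather*}
Take $\vartheta\in C_c^\infty((-\tau,\tau))$ equal to $1$ on $[-\tau/2,\tau/2]$. Then \eqref{ray} remains true with the factor $\vartheta(t)$ inserted.

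The rescaled curves are
$$X(s)=h^{-1}\g_{hy,\sqrt hq}(\sqrt h\,s)=y+sq+\tfrac12s^2a\big(hy,\sqrt h\,q,\sqrt h\,s\big).$$
For $|hy|\leq r_0$ and small $h$ define
$$N_\chi u(y)=\iint\chi(q)\,\vartheta(\sqrt h\,s)\,e^{X^1(s)-y^1}\,u\big(X(s),X'(s)\big)\,ds\,dq .$$
On the support of the integrand,
\begin{equation}\label{gauss}
X^1(s)-y^1\leq C-c_0s^2,\qquad c_0>0 .
\end{equation}
Fix $\rho\in C_c^\infty(\{|x|<1\})$ equal to $1$ for $|x|\leq1/2$. For $0<h\leq r\leq r_0$ put $\rho_r(y)=\rho(hy/r)$ and
$$\mathbf N_j=\rho_rN_{\chi_j}+(1-\rho_r)N^0_{\chi_j}.$$

\begin{Lemma}\label{perturb}
Let $\epsilon=r+\sqrt h$. For Schwartz functions $u$ and $Q$, with $C$ independent of $r$ and $h$,
$$\|(\mathbf N_j-N^0_{\chi_j})u\|_{H^1}\leq C\epsilon\|u\|_{L^2},\qquad\|\mathbf N_jDQ\|_{H^1}\leq C\epsilon\|Q\|_{L^2}.$$
\end{Lemma}

\begin{proof}
Write $\chi=\chi_j$ and substitute $z=q+\frac s2a$, so that $X(s)=y+sz$. The derivative $\p z/\p q=I+\frac t2\p_va$ is within $\frac12$ of the identity. So for fixed $y$ and $s$ this is a diffeomorphism on a ball containing $\supp\chi$. The derivatives of its inverse in $(y,s,z)$ grow at most polynomially in $s$, uniformly in $h$, and $|z|\leq C\langle s\rangle$ on the support. By \eqref{gauss}, $\rho_rN_\chi=T_{\rho_rB}$ with all $|\rho_rB|_m$ uniformly bounded.

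On the support, $a(hy,\sqrt hq,\sqrt hs)-F$ and all its derivatives in $(y,q,s)$ are $O(\epsilon\langle s\rangle)$. Replace $a$ by $F+\theta(a-F)$, $0\leq\theta\leq1$. The bounds just described hold uniformly in $\theta$, and the $\theta$-derivative of the amplitude has seminorms $O(\epsilon)$. At $\theta=0$ the amplitude is $\rho_r\vartheta(\sqrt hs)B_0$, which differs from $\rho_rB_0$ by $O(\sqrt h)$ in every seminorm. Thus $|\rho_r(B-B_0)|_m\leq C_m\epsilon$, and Lemma \ref{amplitude} gives the first estimate.

For the second, $\mathbf N_jD=\rho_rN_\chi D$ because $N^0_\chi D=0$. Along the curves,
$$\frac d{ds}\Big(e^{X^1}Q(X,X')\Big)=e^{X^1}\Big(DQ+(X''-F)\cdot\p_qQ\Big)(X,X').$$
Integrating by parts in $s$, we obtain
$$N_\chi DQ=-\iint\chi\,e^{X^1-y^1}\Big(\sqrt h\,\vartheta'\,Q+\vartheta\,(X''-F)\cdot\p_qQ\Big)(X,X')\,ds\,dq .$$
No $y$-derivative of $Q$ appears here. Since $X''(s)=\ddot\g_{x,v}(t)$, the function $X''-F$ and its derivatives are $O(\epsilon\langle s\rangle)$ on $\supp\rho_r$. The same substitution shows that $\rho_rN_\chi D$ has an amplitude with seminorms $O(\epsilon)$.
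\end{proof}

Let $G$ be the operator on $\cP_2$-valued functions with symbol
$$(G(\xi)u)_j=\eta^{ik}\big(\zeta_iu_{jk}-\tfrac12\zeta_ju_{ik}\big).$$

\begin{Lemma}\label{estimate}
If $r$ is small enough, then for all small $h$ and all $u\in C_c^\infty(\R^n;\cP_2)$ with $u_1=0$,
$$\|u\|_{H^{-1}}\leq C\Big(\sum_j\|\mathbf N_ju\|_{H^1}+\|Gu\|_{H^{-1}}\Big),$$
with $C$ independent of $h$.
\end{Lemma}

\begin{proof}
Decompose the Fourier transform of $u$ orthogonally, as $u=DQ+u^\perp$ with $\widehat{u^\perp}(\xi)\perp\Ran D(\xi)$. By Lemma \ref{model}, $Q$ and $u^\perp$ are Schwartz functions. Lemmas \ref{model} and \ref{perturb} give
\begin{equation}\label{perp}
\|u^\perp\|_{L^2}\leq C\sum_j\|N^0_{\chi_j}u^\perp\|_{H^1}\leq C\sum_j\|\mathbf N_ju\|_{H^1}+C\epsilon\big(\|u^\perp\|_{L^2}+\|Q\|_{L^2}\big).
\end{equation}

Write $\hat Q(\xi)=w\cdot q+w_0$. The quadratic coefficients of $D(\xi)\hat Q$ are $\zeta_iw_j+\zeta_jw_i$, and its coefficient of $q^1$ is $\zeta_1w_0$. Hence $G(\xi)D(\xi)\hat Q=\eta^{ik}\zeta_i\zeta_k\,w$. Now $|\zeta_1|\geq1$, and
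$$|\eta^{ik}\zeta_i\zeta_k|=\big|(1+i\xi_1)^2+|\xi'|^2\big|=\big|1+i(\xi_1+|\xi'|)\big|\,\big|1+i(\xi_1-|\xi'|)\big|\geq\langle\xi\rangle .$$
Using $|G(\xi)|\leq C\langle\xi\rangle$ and $u_1=0$, we get
$$\|Q\|_{L^2}\leq C\big(\|u^\perp\|_{L^2}+\|Gu\|_{H^{-1}}\big).$$
For small $\epsilon$ the last term of \eqref{perp} can now be absorbed. The lemma follows since $\|u\|_{H^{-1}}\leq C(\|Q\|_{L^2}+\|u^\perp\|_{L^2})$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}

Fix $r$ as in Lemma \ref{estimate}. For small $\delta>0$, the set $\Pi\cap\{x^1\leq\delta\}$ is a compact subset of $\{|x|<r/4\}$. Choose $\kappa\in C_c^\infty(\{|x|<r/4\})$ equal to $1$ near this set. Then $(1-\kappa)f$ and $f\,d\kappa$ are supported in $\{x^1>\delta\}$. Put
$$u(y,q)=e^{-y^1}\kappa(hy)\,f(hy,\sqrt h\,q).$$
Then $u_1=0$. Since $y^1\geq0$ on $\supp u$, the coefficients of $u$ and their derivatives are bounded uniformly in $h$. Below, $\mathcal E$ stands for any quantity which is $O(h^{-k}e^{-\delta/h})$ for some $k$.

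By \eqref{gaugeeq}, $(Gu)_j$ equals $h\Gamma^l(hy)u_{jl}$ plus terms containing $f\,d\kappa$. Hence
$$\|Gu\|_{H^{-1}}\leq Ch\|u\|_{H^{-1}}+\mathcal E .$$

By \eqref{ray}, for $|hy|\leq r$ we have
$$N_{\chi_j}u(y)=-e^{-y^1}\iint\chi_j(q)\,\vartheta(\sqrt h\,s)\,\big((1-\kappa)f\big)(hX,\sqrt h\,X')\,ds\,dq .$$
The integrand vanishes unless $X^1(s)>\delta/h$, and then $y^1\geq\delta/h-C$ by \eqref{gauss}. So $\|\rho_rN_{\chi_j}u\|_{H^1}=\mathcal E$.

On $\supp(1-\rho_r)$ we have $|y|\geq r/2h$, while $u$ is supported in $\{|y|\leq r/4h\}$. A parabola from such a point $y$, with $q\in\supp\chi_j$, can meet $\supp u$ only when $s^2\geq|y|/C$. Thus $N^0_{\chi_j}u$ and its gradient are $O(e^{-|y|/C})$ there, with a rate independent of $\delta$. If $\delta$ is small enough, this gives $\|(1-\rho_r)N^0_{\chi_j}u\|_{H^1}=\mathcal E$.

Lemma \ref{estimate} now shows that $\|u\|_{H^{-1}}=\mathcal E$. Let $\varphi\in C_c^\infty(\{x^1<\delta/2\})$. The pairing of any coefficient of $\kappa f$ with $\varphi$ is a power of $h$ times the pairing of the corresponding coefficient of $u$ with $e^{y^1}\varphi(hy)$. It is therefore $O(h^{-k}e^{-\delta/2h})$ for some $k$. Letting $h\to0$, we conclude that $\kappa f=0$ on $\{x^1<\delta/2\}$. \qed

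\section{Proofs of the rigidity theorems}

\subsection{The local theorem}

\begin{proof}[Proof of Theorem \ref{local}]
Apply Lemma \ref{gauge} and Propositions \ref{identity} and \ref{linear}. After the pullback by $\Phi$ we have $\tilde L=L$ near $p$. So $\Phi$ is the required local isomorphism.
\end{proof}

\subsection{Systems with a potential}

Assume that two systems have the same lens data at the energies in $J$. Let $\cU\subset TN$ be the open set of states $z$ with energy in $J$ such that $\phi_tz\in TO$ for some $t\leq0$ and for some $t\geq0$. For $z\in\cU$ set
$$\Psi(z)=\tilde\phi_{-t}\phi_tz,\qquad\text{for any }t\text{ with }\phi_tz\in TO .$$
By the equality of the lens data, this is defined and independent of $t$. So $\Psi$ is smooth and intertwines the two flows.

The map $\Psi$ is injective. Indeed, suppose $\Psi z=\Psi z'$, and let $\phi_tz$ and $\phi_{t'}z'$ lie in $TO$. These two states are taken at the times $t$ and $t'$ by one trajectory of the second system. The same is then true for the first system, so $z=z'$.

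We will use the following observation.
\begin{itemize}
\item[$(*)$] Let $\psi$ be a local isomorphism on an open set $W\supset O$, equal to the identity on $O$. If the trajectory through $z\in\cU$ reaches $O$ without leaving $W$, forwards or backwards in time, then $\Psi(z)=d\psi(z)$.
\end{itemize}
It holds because $\psi$ maps that trajectory to a trajectory of the second system with the same state in $O$. We write $\pi$ for the projection to the base.

\begin{proof}[Proof of Theorem \ref{global}]
By (R), $(x,0)\in\cU$ for all $x\in M$ with $U(x)<c$. Define $\psi$ to be the identity on $O$, and put $\psi(x)=\pi\Psi(x,0)$ when $(x,0)\in\cU$. The two definitions agree on the overlap, so $\psi$ is smooth on $O\cup\{U<c\}$. Let $W\supset O$ be the set of points near which $\psi$ is a local isomorphism.

Suppose that some point of $M\cap\{U<c\}$ is not in $W$. By compactness there is such a point $p$ at which $U$ is smallest. Then $\{U<U(p)\}\subset W$. Condition (R) implies $dU(p)\neq0$, so $p$ is a limit of points of $W$. Hence $d\psi_p$ is an isometry, and $\psi$ is a diffeomorphism near $p$. We use it to pull the second system back to a neighborhood of $p$. There it coincides with the first system on $\{U<U(p)\}$.

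By (R) and conservation of energy, $\g_p(t)\in W$ for all $t\in[t_-,t_+]\setminus\{0\}$. Let $T>0$ be small and let $z$ be close to $\phi_{-T}(p,0)$. The backward trajectory of $z$ and the forward trajectory of $\phi_{2T}z$ both reach $O$ within $W$. By $(*)$,
$$\tilde\phi_{2T}\big(d\psi(z)\big)=\tilde\phi_{2T}\Psi(z)=\Psi(\phi_{2T}z)=d\psi(\phi_{2T}z).$$
So Theorem \ref{local} applies. It gives a local isomorphism $\psi'$ from a neighborhood of $p$ into $\tN$ which equals $\psi$ on $\{U<U(p)\}$.

Fix $T$ so small that $\g_p([-T,0])$ lies in this neighborhood. For $x$ near $p$, the curve $\psi'\circ\g_x$ is a trajectory of the second system on $[-T,0]$. By $(*)$, its state at time $-T$ is $\Psi(\phi_{-T}(x,0))$. Hence $\Psi(x,0)=(\psi'(x),0)$. This means that $\psi=\psi'$ near $p$, so $p\in W$, a contradiction.

Thus $\psi$ is a local isomorphism on $O\cup\{U<c\}$. By $(*)$, $\Psi(x,0)=(\psi(x),0)$ for every $x$ in this set with $U(x)\in J$. If $\psi(x)=\psi(x')$ and $x\in M$, then $U(x')=U(x)\in J$, and the injectivity of $\Psi$ gives $x=x'$. So $\psi$ is injective.

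If $c=\infty$, then $\psi(N)$ is open. It is also closed, since it is the union of $O\cup\p M$ and the compact set $\psi(M)$. Hence it is all of $\tN$.
\end{proof}

\subsection{Metrics with a symmetry}

\begin{proof}[Proof of Theorem \ref{killing}]
In boundary normal coordinates write $g=dr^2+g_r$ and $\tg=dr^2+\tg_r$. At a strictly convex boundary the lens data determine the full Taylor series of $g_r$ at $r=0$ \cite{LSU,SU09}. So these series agree. In the same coordinates $K$ and $\tilde K$ are tangent to the level sets of $r$ and independent of $r$, so they agree too.

Extend $g_r$ smoothly to $r<0$, and average the extension over the closure of the flow of $K$ in the isometry group of $\p M$. This gives a collar $O$, common to both manifolds, on which $K=\tilde K$ is Killing. If $O$ is thin, convexity prevents a geodesic which leaves $M$ or $\tM$ from returning. The two geodesic flows then have the same lens data at all positive energies, in the sense of Section 1. Since $M$ is non-trapping, $\cU$ consists of all nonzero vectors. The map $\Psi$ intertwines the flows induced by $K$ and $\tilde K$, since these are flows of isometries which agree on $O$.

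Define $\psi$ to be the identity on $O$, and put $\psi(x)=\pi\Psi(K(x)/|K(x)|^2)$ where $K(x)\neq0$. This map is smooth, and $d\psi(K)=\tilde K$. Let $W$ be the set of points near which $\psi$ is a local isometry. Suppose that some point with $K\neq0$ is not in $W$, and choose such a point $p\in M$ at which $|K|$ is largest.

Let $\g$ be the geodesic with initial vector $K(p)/|K(p)|^2$. Along it $\langle K,\dot\g\rangle=1$ and $|\dot\g|=1/|K(p)|$. Therefore $|K|\geq|K(p)|$ on $\g$, with equality only where $\g$ is tangent to $K$. By hypothesis, $\g(t)\in W$ for all $t\neq0$. Moreover $d|K|(p)\neq0$, since otherwise the orbit of $K$ through $p$ would be a trapped geodesic. As before, $\psi$ is a diffeomorphism near $p$.

Choose coordinates $(y,\theta)$ near $p$ with $K=\p_\theta$. Both $g$ and $\psi^*\tg$ are independent of $\theta$. Write
$$g=\bar g+\frac{(d\theta-\alpha)^2}{2U},\qquad U=\frac1{2|K|^2},$$
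where $\bar g$, $\alpha$ and $U$ depend only on $y$. On $\{\xi_\theta=1\}$ the geodesic Hamiltonian is $\frac12|\xi+\alpha|^2_{\bar g}+U$. So the geodesics with $\langle K,\dot\g\rangle=1$ project to the trajectories of the system $(\bar g,d\alpha,U)$, and $\g$ projects to the trajectory at rest at $y(p)$.

Decompose $\psi^*\tg$ in the same way, with 1-form $\tilde\alpha$. The two reduced systems coincide on $\{U<U(p)\}$. By $(*)$, exactly as in the previous proof, they satisfy the hypotheses of Theorem \ref{local}. Let $\Phi$ be the resulting local isomorphism. The form $\Phi^*\tilde\alpha-\alpha$ is closed and vanishes on $\{U<U(p)\}$, so it equals $d\sigma$ with $\sigma=0$ on that set. Then
$$(y,\theta)\mapsto(\Phi(y),\theta+\sigma(y))$$
pulls $\psi^*\tg$ back to $g$. Its composition with $\psi$ is a local isometry $\psi'$ which equals $\psi$ on $\{U<U(p)\}$. Following the geodesics with initial vectors $K(x)/|K(x)|^2$ back for a time $T$ and using $(*)$, we find as before that $\psi=\psi'$ near $p$. This is a contradiction. Hence $W\supset\{K\neq0\}$.

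A geodesic with $\langle K,\dot\g\rangle\neq0$ avoids the zeros of $K$. By $(*)$, $\Psi(z)=d\psi(z)$ whenever $\langle K,z\rangle\neq0$. The zero set of $K$ is nowhere dense in $M$, so by continuity $\pi\Psi(z)$ depends only on $\pi z$, for every $z\neq0$. Thus $\psi$ extends to a smooth map $N\to\tN$. By continuity it is a local isometry with $d\psi=\Psi$. It is injective because $\Psi$ is, and it is onto because its image is open and closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{michel}]
(a) For simple metrics the boundary distance function determines the boundary metric and the lens data \cite{Mi}. Let $K$ generate the action, and let $\g$ be a geodesic tangent to a nonzero value of $K$. The normal component of $K$ along $\g$ is a Jacobi field which vanishes at each tangency. It is not identically zero, since otherwise $\g$ would be an orbit of $K$ and would be trapped. Two tangencies would therefore be conjugate points. So Theorem \ref{killing} applies.

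(b) The hypothesis means that $d\alpha=0$ in the local decomposition above. Let $\g$ be a geodesic with $\langle K,\dot\g\rangle=1$. Write $\g(t)=e^{\theta(t)K}\beta(t)$, where $\dot\theta=|K|^{-2}(\g)$. Then $\beta$ lies in a leaf of $K^\perp$, and solves $\nabla_{\dot\beta}\dot\beta=-\nabla U$ in that leaf. Its velocity vanishes exactly when $\g$ is tangent to $K$. The equation is reversible, so if this happens twice in $M$, then $\beta$ is periodic and stays in $M$. The flow of $K$ preserves $M$, so $\g$ is trapped, a contradiction.
\end{proof}

\section{Examples}

\begin{Example}\label{gravity}
Let $\Sigma$ be a closed manifold and $M=\Sigma\times[0,1]$. Let $g=ds^2+g_s$, where $g_s$ is an arbitrary family of metrics on $\Sigma$. Let $U=s$, and let $\Omega$ be any closed 2-form pulled back from $\Sigma$. A particle released from rest falls along $s(t)=s_0-t^2/2$, so (R) holds at every point. It continues to hold after any small perturbation of $(g,\Omega,U)$. Theorem \ref{global} applies however many necks, bulges and closed geodesics $g$ has.
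\end{Example}

\begin{Example}\label{warped}
Let $(M_0,g_0)$ be non-trapping with strictly convex boundary. Enlarge it by a thin convex collar to $N_0$. Choose a convex function $\varphi\geq0$ on $N_0$ which vanishes on $M_0$, is strictly convex where it is positive, and exceeds $1$ on $\p N_0$. On $\R^2_w\times N_0$ take
$$g=|dw|^2+b(|w|)^2g_0,\qquad M=\{|w|^2/4+\varphi\leq1\},$$
where $b=1$ on $[0,1]$, and $b'$ is positive and small on $(1,\infty)$.

The Hessian of $|w|^2/4+\varphi$, evaluated on a vector $(\dot w,\dot x)$, is
$$\tfrac12|\dot w|^2+\tfrac12|w|\,bb'\,|\dot x|^2_{g_0}+\nabla^2\varphi(\dot x,\dot x)+O\big(b'|\dot w||\dot x|_{g_0}\big).$$
This is positive definite on $\p M$, so the boundary is strictly convex. A geodesic either is a straight line in $w$, or projects to a geodesic of $N_0$ with speed bounded below. So $M$ is non-trapping, and Corollary \ref{michel}(b) applies to the rotations in $w$.

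The manifold $M$ contains the Riemannian product of $M_0$ with the unit disc. If $M_0$ is one of the manifolds of \cite{La,Am}, then $M$ has no strictly convex function, since such a function would restrict to one on $M_0$.
\end{Example}

\begin{Example}\label{cycloid}
This example uses the perfect focusing of crossed electric and magnetic fields, known from the cycloidal mass spectrometer \cite{BH}. Identify $\R^2$ with $\mathbb C$, with the Euclidean metric and $Yv=iv$. Let $b\not\equiv0$ be supported in the unit disc, with $|b|,|\nabla b|\leq\frac12$, and put
$$U(z)=\operatorname{Im}z+b(z),\qquad\tilde U(z)=\operatorname{Im}z+b(z-2\pi).$$
Let $M=\tM=\{|z|\leq R\}$ with $R$ large, $O=\mathbb C\setminus M$, and $J=(-R-1,R+1)\supset U(M)$.

Along a trajectory of the first system, the center $c=z+i(\dot z-1)$ satisfies
$$\dot c=1-i\nabla b,\qquad\frac d{dt}(\dot z-1)=i(\dot z-1)-\nabla b .$$
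Thus $\operatorname{Re}\dot c\geq\frac12$, and every trajectory leaves $M$ in both directions of time. On a time interval on which $z$ avoids $\supp b$ we have $z(t+2\pi)=z(t)+2\pi$. The formula
$$\tilde z(t)=z(t-2\pi)+2\pi$$
gives an energy preserving bijection onto the trajectories of the second system. If $z$ never meets $\supp b$, then $\tilde z=z$.

Suppose that the energy is in $J$. Whenever $z\in\supp b$, both $\dot z$ and $c$ are $O(\sqrt R)$. So if $z(t_0)\in\supp b$, then $z$ avoids $\supp b$ for $|t-t_0|\geq C\sqrt R$. Consequently $\tilde z=z$ for $|t-t_0|\geq C\sqrt R+2\pi$. At the remaining times the two equations above show that $z$ and $\tilde z$ are $O(\sqrt R)$, so both lie in $M$. Hence the two systems have the same lens data at the energies in $J$.

An isometry of the plane which is the identity on $O$ is the identity, and $U\neq\tilde U$. So the conclusion of Theorem \ref{global} fails. What fails in (R) is the second part: away from $\supp b$, a particle released from rest moves on a cycloid and stops again after time $2\pi$.
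\end{Example}

\begin{thebibliography}{99}

\bibitem{Ab} N. H. Abel, \emph{Aufl\"osung einer mechanischen Aufgabe}, J. Reine Angew. Math. 1 (1826), 153--157.

\bibitem{AL} S. Alexakis and M. Lassas, \emph{Lens rigidity in 2D: the reconstruction of a Riemann surface from its geodesic lengths}, arXiv:2510.27085.

\bibitem{Am} S. Amar, \emph{A simple manifold with no convex foliation in three dimensions and above}, arXiv:2611.39351.

\bibitem{AZ} Y. M. Assylbekov and H. Zhou, \emph{Boundary and scattering rigidity problems in the presence of a magnetic field and a potential}, Inverse Probl. Imaging 9 (2015), 935--950.

\bibitem{BH} W. Bleakney and J. A. Hipple, \emph{A new mass spectrometer with improved focusing properties}, Phys. Rev. 53 (1938), 521--529.

\bibitem{DPSU} N. S. Dairbekov, G. P. Paternain, P. Stefanov and G. Uhlmann, \emph{The boundary rigidity problem in the presence of a magnetic field}, Adv. Math. 216 (2007), 535--609.

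\bibitem{FB} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. 88 (1952), 141--225.

\bibitem{GN} M. L. Gerver and N. S. Nadirashvili, \emph{Inverse problem of mechanics at high energies}, Comput. Seismology 15 (1983), 118--125.

\bibitem{He} G. Herglotz, \emph{\"Uber die Elastizit\"at der Erde bei Ber\"ucksichtigung ihrer variablen Dichte}, Z. Math. Phys. 52 (1905), 275--299.

\bibitem{Ho85} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{Ho97} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{Jo} A. Jollivet, \emph{On inverse problems in electromagnetic field in classical mechanics at fixed energy}, J. Geom. Anal. 17 (2007), 275--319.

\bibitem{La} K. Lam, \emph{Simple manifolds need not admit strictly convex foliations}, arXiv:2611.39358.

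\bibitem{LSU} M. Lassas, V. Sharafutdinov and G. Uhlmann, \emph{Semiglobal boundary rigidity for Riemannian metrics}, Math. Ann. 325 (2003), 767--793.

\bibitem{Mi} R. Michel, \emph{Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}, Invent. Math. 65 (1981), 71--83.

\bibitem{MT} S. Mu\~noz-Thon, \emph{The boundary and scattering rigidity problems for simple MP-systems}, arXiv:2312.02506.

\bibitem{Ni} F. Nicoleau, \emph{Inverse semiclassical scattering at fixed energy}, arXiv:2609.02175.

\bibitem{No} R. G. Novikov, \emph{Small angle scattering and X-ray transform in classical mechanics}, Ark. Mat. 37 (1999), 141--169.

\bibitem{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005), 1093--1110.

\bibitem{SU98} P. Stefanov and G. Uhlmann, \emph{Rigidity for metrics with the same lengths of geodesics}, Math. Res. Lett. 5 (1998), 83--96.

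\bibitem{SU09} P. Stefanov and G. Uhlmann, \emph{Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds}, J. Differential Geom. 82 (2009), 383--409.

\bibitem{SUV16} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Boundary rigidity with partial data}, J. Amer. Math. Soc. 29 (2016), 299--332.

\bibitem{SUV21} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021), 1--95.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. 205 (2016), 83--120.

\bibitem{Va} A. Vasy, \emph{A semiclassical approach to geometric X-ray transforms in the presence of convexity}, arXiv:2012.14307.

\bibitem{Zh} H. Zhou, \emph{Lens rigidity with partial data in the presence of a magnetic field}, arXiv:1605.06257.

\end{thebibliography}

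\end{document}
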